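\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{latexsym}
\usepackage{amsmath}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\h{\mathfrak h}
\def\one{\mathbf 1}
\def\N{\mathcal N}
\def\T{\mathcal T}
\def\Reg{\mathcal O}
\def\V{\mathcal V}
\def\HS{{\rm HS}}
\def\im{\mathop{\rm Im}}
\def\re{\mathop{\rm Re}}
\def\ra{\rightarrow}
\def\lan{\langle}
\def\ran{\rangle}
\newcommand{\head}[1]{\bigskip\noindent{\bf #1}\par\nopagebreak\bigskip}
\newcommand{\pf}{\noindent{\it Proof:} }
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}

\begin{document}
\title{\large{\bf Analytic continuation of the Green function \\
and scattering on hyperbolic groups}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\begin{quote}
{\small \begin{center} {\bf Abstract} \end{center}
\hspace*{0.4cm} {\sl Let $L$ be the adjacency operator of a Cayley graph of a
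hyperbolic group. A quadratic equation of Fredholm type is derived for the
Green function of $L$. It implies that the resolvent continues analytically
across the real axis at every energy outside a closed set of measure zero.
At these energies there is no singular spectrum and the limiting absorption
principle holds. For potentials $q=O(|x|^{-p})$ with $p>1$ we prove that the
wave operators for $L$ and $L+q$ exist and are complete. The same results hold
for the Laplacian on the universal cover of any closed manifold of negative
curvature.}}
\end{quote}

\vspace*{5mm}

\head{Introduction}

Let $\Gamma$ be a group with identity $e$ and a finite symmetric generating
set $S$, and let $|x|$ be the word length of $x\in\Gamma$. The adjacency
operator of the Cayley graph acts in $\ell^2(\Gamma)$ by
$$
(L\psi)(x)=\sum_{s\in S}\psi(xs),
$$
and the Laplacian is $L-|S|$. The resolvent $R(z)=(L-z)^{-1}$ commutes with left
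translations, so its matrix elements have the form $G_z(x^{-1}y)$. We call $G_z$
the Green function. The spectral measure of $L$ in the unit vector at $e$ is
the Kesten measure. The group is hyperbolic if there is a $\delta$ such that the
Gromov product $(x|y)=\frac12(|x|+|y|-|x^{-1}y|)$ satisfies
\begin{equation}\label{hyp}
(x|w)\geq\min\{(x|y),(y|w)\}-\delta \qquad (x,y,w\in\Gamma).
\end{equation}

Allard and Froese \cite{AF} proved a Mourre estimate for $L+q$ on a binary tree,
where $q$ is a decaying potential. They asked what can be said about the
continuous spectrum on the Cayley graph of a group that is not free, and how it
reflects properties of the group. We treat every hyperbolic group, with every
finite generating set. Their proof starts from an explicit diagonalization,
and none is available here. We study the Green function directly instead.

Let $W_\beta$ be multiplication by $e^{-\beta|x|}$, with $\beta>0$ small, and let
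$\chi_N$ be the projection onto the ball $|x|\leq N$. We will show that there is a
closed set $\N\subset\R$ of Lebesgue measure zero such that \par
(i) near each $E\notin\N$, the operator $W_\beta R(z)W_\beta$, $\im z>0$, is a
convergent power series in $(z-E)^{1/m}$ for some integer $m$; \par
(ii) at each $E\in\N$, $\|W_\beta R(z)W_\beta\|\ra\infty$ as $z\ra E$; \par
(iii) $\|\chi_NR(E+i0)\chi_M\|\leq C(NM)^{1/2}$, locally uniformly for $E$ in
$\Reg=\R\setminus(\N\cup\T)$. \par
\noindent Here $\T$ is the set of thresholds, that is, of those $E\notin\N$ at
which $m=1$ is impossible. It has no accumulation point outside $\N$, so $\Reg$ is
open and has full measure. By (i), the spectrum of $L$ is purely absolutely
continuous outside $\N$, and the Kesten measure has a real analytic density on
$\Reg$. The precise statements are Theorem \ref{main}, Theorem \ref{kesten} and
Lemma \ref{lap}.

For a real potential with $q(x)=O(|x|^{-p})$, $p>1$, we deduce in Theorem
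\ref{scat} that \par
(1) the eigenvalues of $L+q$ in $\Reg$ have finite multiplicity and no
accumulation point in $\Reg$; \par
(2) $L+q$ has no singular continuous spectrum outside $\N$; \par
(3) the wave operators for $L$ and $L+q$ exist and are complete. \par
\noindent No energies are excluded in (3). The proofs allow matrix coefficients
and exponentially decaying hopping. They also apply to periodic Schr\"odinger
operators on the universal cover of a closed manifold of negative curvature,
without any pinching assumption (Theorem \ref{manifold}).

For the regular tree of degree three, $\N$ is empty and $\T=\{\pm2\sqrt2\}$. In
general $\N$ is needed. It equals $\{\pm2\}$ for $\Z$, and it contains the
eigenvalue $-2$ for $\Z_3*\Z_3$. We do not prove that $\N$ is always countable,
and so we do not exclude singular continuous spectrum inside $\N$. Some
hypothesis on the group is needed too. The lamplighter group has a Cayley graph
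with pure point spectrum that is dense in an interval \cite{GZ}.

The continuous spectrum is well understood for virtually abelian groups, by
Floquet theory \cite{GN}. It is also well understood for virtually free groups
and periodic trees, where the Green function is algebraic \cite{Wo,FS,ABS}.
Bordenave \cite{Bo} surveys what is known beyond these cases, and proves
logarithmic continuity of the Kesten measure for many indicable groups.
Nachmias \cite{Na} recently excluded eigenvalues for the regular tilings of the
hyperbolic plane, and Becker and Oltman \cite{BO} obtained absolutely continuous
spectrum for a random operator on one of them. On a general hyperbolic group,
the singularity of the Green function at the top of the spectrum was found by
Gou\"ezel \cite{Go}, following work with Lalley \cite{GL}. Ledrappier and Lim
\cite{LL} did the same for manifolds. These papers rest on Ancona's inequalities
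\cite{An}, which use the positivity of the Green function, and positivity is lost
inside the spectrum. Absolute continuity on Hadamard manifolds has been proved
under extra geometric hypotheses, such as homogeneity; see \cite{BMP}.

Our substitute for Ancona's inequalities is an exact formula that expresses
$G_z(g)$ quadratically in terms of values of $G_z$ at about half the distance.
It comes from commuting the resolvent with functions that extend to the boundary
of the group. Such commutators are familiar in noncommutative geometry
\cite{Co,EN}, and on free groups they detect rationality \cite{DR}. Since the
formula halves distances, its linearization is compact on a space of slowly
growing functions. The bounded solutions therefore form, locally, an analytic set
of finite dimension, which takes the place of the algebraic curve of the free
case. The extraction of a Puiseux branch from this set is modelled on analytic
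bifurcation theory \cite{BT}. The scattering theory follows the plan of Agmon
\cite{Ag}, with bounds in the form given in \cite{AH}.

\head{Periodic operators and the spaces $X_\beta$}

From now on $\Gamma$ is hyperbolic. Let $\h$ be a separable Hilbert space and
write $\ell^2=\ell^2(\Gamma;\h)$. We denote by $S_n$ the sphere $|x|=n$, by $P_U$ the
projection onto functions supported in $U\subset\Gamma$, and by $\|\cdot\|_\HS$
the Hilbert--Schmidt norm.

A kernel is a function $a$ from $\Gamma$ to the bounded operators on $\h$. It
defines the matrix $T_a$ with entries $a(x^{-1}y)$. Products of matrices
correspond to the convolution $(a*b)(g)=\sum_wa(w)b(w^{-1}g)$, whose unit we call
$\one$. Note that
$$
\sum_g\|a(g)\|_\HS^2=\|T_aP_{\{e\}}\|_\HS^2 .
$$
By a {\it periodic operator} we mean $H=T_h$, where $h(g^{-1})=h(g)^*$ and
\begin{equation}\label{decay}
\sum_g e^{\kappa|g|}\|h(g)\|_\HS<\infty
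\end{equation}
for some $\kappa>0$. It is bounded and self-adjoint. The operator $L$ is the case
where $\h=\C$ and $h$ is the indicator function of $S$. We write $R(z)=(H-z)^{-1}$
and let $G_z$ be its kernel.

Fix $\alpha>0$ with $e^{\alpha\delta}\leq2$ and $2\alpha\leq\kappa$, and put
$\beta_0=\alpha/4$. For a kernel $a$ and a real number $\beta$, define
$$
[a]_n=\Big(\sum_{g\in S_n}\|a(g)\|^2\Big)^{1/2},\qquad
\|a\|_\beta=\sup_{n\geq0}e^{-\beta n}[a]_n .
$$
Let $X_\beta$ be the Banach space of kernels with $\|a\|_\beta<\infty$.
Translation by $s$ changes lengths by at most $|s|$, so for $|\beta|\leq\beta_0$
\begin{equation}\label{shift}
\|a(s^{-1}\,\cdot\,)\|_\beta+\|a(\,\cdot\,s)\|_\beta
\leq Ce^{\alpha|s|/2}\|a\|_\beta .
\end{equation}
In particular, convolution with $h$ on either side is bounded on these spaces.

\begin{lemma}\label{compact}
If $0\leq\gamma<\beta\leq\beta_0$, the map $a\mapsto h*a*h$ is compact from
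$X_\gamma$ to $X_\beta$.
\end{lemma}

\pf By (\ref{decay}) we can approximate $h$, in the norm
$\sum_ge^{\kappa|g|}\|h(g)\|$, by finitely supported kernels $h_j$ whose values have
finite rank. Let $a_j$ be the restriction of $a$ to $|g|\leq j$. Then
$\|a-a_j\|_\beta\leq e^{-(\beta-\gamma)j}\|a\|_\gamma$. The maps
$a\mapsto h_j*a_j*h_j$ have finite rank, and by (\ref{shift}) they converge in norm
to the given one. $\Box$

\medskip

We will use the rapid decay property of hyperbolic groups \cite{J,dH}. It
states that there are constants $C$ and $r$ such that
\begin{equation}\label{rd}
\|\xi*\eta\|_{\ell^2}\leq C(1+k)^r\|\xi\|_{\ell^2}\|\eta\|_{\ell^2}
\end{equation}
for all scalar functions $\xi,\eta$ with $\xi$ supported in the ball of radius $k$.

\begin{lemma}\label{blocks}
Let $a\geq0$ be a scalar kernel, and put $A=(\sum_{|l-m|\leq k}[a]_l^2)^{1/2}$. Then
$$
\|P_{S_m}T_aP_{S_k}\|\leq C(1+k)^rA .
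$$
If $(x|w)\leq D$ for all $x\in U$ and $w\in U'$, then
$$
\|P_{U\cap S_m}T_aP_{U'\cap S_k}\|_\HS\leq C_DA .
$$
Both bounds remain true when the two projections are interchanged.
\end{lemma}

\pf Only the values $a(g)$ with $||g|-m|\leq k$ occur in these matrices, so we may
set the others equal to zero. Put $\check a(g)=a(g^{-1})$. Then
$T_a\xi=\xi*\check a$, and the first bound is (\ref{rd}).

For the second it is enough to show that each $g$ has boundedly many
factorizations $g=x^{-1}w$ with $|x|=m$ and $(x|w)\leq D$. For such a
factorization,
$$
(x^{-1}|g)=\tfrac12(m+|g|-|w|)=m-(x|w)\geq m-D .
$$
If $x_1$ and $x_2$ come from two factorizations, (\ref{hyp}) gives
$(x_1^{-1}|x_2^{-1})\geq m-D-\delta$, that is, $|x_1x_2^{-1}|\leq2D+2\delta$. This
bounds their number. The last assertion follows by taking adjoints, since
$[\check a]_l=[a]_l$. $\Box$

\medskip

Apply the first bound to the scalar kernel $\|a(g)\|$ and sum over $m$ and $k$.
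For any kernel $a$ this gives
\begin{equation}\label{weight}
\|W_\beta T_aW_\beta\|\leq C\|a\|_\gamma \qquad (0\leq\gamma<\beta).
\end{equation}

\head{A quadratic equation for the Green function}

We need cutoff functions which separate the two ends of a geodesic through $e$,
and whose gradients decay.

\begin{lemma}\label{cutoff}
There are a constant $D$, a finite partition of $\Gamma$ into sets $U_i$, sets
$V_i,O_i\subset\Gamma$, and functions $f_i:\Gamma\ra[0,1]$, such that \par
{\rm(a)} if $x\in U_i$, $y\neq x$ and $(x|y)=0$, then $y\in V_i$; \par
{\rm(b)} $f_i=1$ on $U_i$, $f_i=0$ on $V_i$, and
$|f_i(ws)-f_i(w)|\leq8e^{\alpha|s|-\alpha|w|}$ for all $w,s\in\Gamma$; \par
{\rm(c)} $(x|w)\leq D$ if $x\in U_i$ and $w\in O_i$, while $(y|w)\leq D$ if
$y\in V_i$ and $w\notin O_i$.
\end{lemma}

\pf Put $\rho_0(x,y)=e^{-\alpha(x|y)}$ for $x\neq y$ and $\rho_0(x,x)=0$. By
(\ref{hyp}), $\rho_0(x,w)\leq2\max\{\rho_0(x,y),\rho_0(y,w)\}$. Frink's lemma (see
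\cite{Sch}) then provides a metric $\rho$ with $\rho_0/4\leq\rho\leq\rho_0$.

If $|x|\geq n$, the point of $S_n$ on a geodesic from $e$ to $x$ is within
$\rho$-distance $e^{-\alpha n}$ of $x$. So $(\Gamma,\rho)$ is totally bounded, and
we can partition it into finitely many sets $U_i$ of diameter at most $1/8$. Define
$$
V_i=\{y:\rho(y,U_i)\geq\tfrac18\},\qquad O_i=\{w:\rho(w,U_i)\geq\tfrac1{16}\},
$$
and $f_i(w)=\max\{0,1-8\rho(w,U_i)\}$. In (a) we have $\rho(x,y)\geq1/4$, so
$y\in V_i$. Part (b) holds because $(w|ws)\geq|w|-|s|$. In both cases of (c) the two
points are at $\rho$-distance at least $1/16$, so we can take
$D=\alpha^{-1}\log16$. $\Box$

\medskip

For each $g\neq e$ cut a geodesic word for $g$ in the middle, and write
$$
g=x_g^{-1}y_g,\qquad |x_g|=\lfloor|g|/2\rfloor,\qquad |y_g|=\lceil|g|/2\rceil .
$$
Then $x_g\neq y_g$ and $(x_g|y_g)=0$. Let $i=i(g)$ be the index with $x_g\in U_i$,
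so that $y_g\in V_i$. For kernels $a$ and $b$ define $Q(a,b)(e)=0$ and
$$
Q(a,b)(g)=\sum_{w,s\in\Gamma}\big(f_i(ws)-f_i(w)\big)\,
a(x_g^{-1}w)\,h(s)\,b(s^{-1}w^{-1}y_g).
$$
This is the $(x_g,y_g)$ entry of $T_a[H,f_i]T_b$. The next lemma is the main
estimate. The growth exponent of $Q(a,b)$ is the average of those of $a$ and $b$.

\begin{lemma}\label{bilinear}
If $|\beta|,|\gamma|\leq\beta_0$, then the sum defining $Q$ converges absolutely and
$$
\|Q(a,b)\|_{(\beta+\gamma)/2}\leq C\|a\|_\beta\|b\|_\gamma .
$$
\end{lemma}

\pf Take norms inside the sum and use Lemma \ref{cutoff}(b). For fixed $s$, the
translate $b(s^{-1}\,\cdot\,)$ is controlled by (\ref{shift}), and
$\sum_s\|h(s)\|e^{3\alpha|s|/2}$ is finite. It is therefore enough to estimate
$$
c(g)=\sum_wa(x_g^{-1}w)\,e^{-\alpha|w|}\,b(w^{-1}y_g)
$$
for scalar kernels $a,b\geq0$ with $\|a\|_\beta=\|b\|_\gamma=1$.

Let $m=\lfloor n/2\rfloor$ and $m'=\lceil n/2\rceil$. Different $g\in S_n$ give
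different pairs $(x_g,y_g)$, so
$$
[c]_n\leq\sum_i\sum_{k\geq0}e^{-\alpha k}
\|P_{U_i\cap S_m}T_aP_{S_k}T_bP_{V_i\cap S_{m'}}\|_\HS .
$$
Split $S_k$ into $S_k\cap O_i$ and $S_k\setminus O_i$. On the first part, bound the
factor containing $T_a$ in Hilbert--Schmidt norm and the factor containing $T_b$ in
operator norm. On the second part do the reverse. By Lemma \ref{cutoff}(c),
Lemma \ref{blocks} applies in both cases. The norm above is thus at most
$$
C(1+k)^r\Big(\sum_{|l-m|\leq k}[a]_l^2\Big)^{1/2}
\Big(\sum_{|l-m'|\leq k}[b]_l^2\Big)^{1/2}
\leq C(1+k)^{r+1}e^{\beta m+\gamma m'}e^{(|\beta|+|\gamma|)k}.
$$
Since $|\beta|+|\gamma|\leq\alpha/2$, the sum over $k$ converges. Hence
$[c]_n\leq Ce^{(\beta+\gamma)n/2}$. $\Box$

\begin{lemma}\label{green}
Let $\im z>0$. Then $G_z\in X_{-\epsilon}$ for some $\epsilon=\epsilon(z)>0$, the map
$z\mapsto G_z$ is holomorphic with values in $X_0$, and $a=G_z$ satisfies
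\begin{equation}\label{system}
h*a=a*h=\one+za,\qquad a(g)=Q(a,a)(g)\quad\mbox{for } g\neq e .
\end{equation}
\end{lemma}

\pf We have $R(z)=-z^{-1}+z^{-1}R(z)H$, and $R(z)HP_{\{e\}}$ is a holomorphic family of
Hilbert--Schmidt operators. This gives the holomorphy in $X_0$.

The decay is the Combes--Thomas argument. If $\omega=\epsilon\min\{|x|,j\}$, then
$$
\|e^\omega He^{-\omega}-H\|\leq\sum_s\|h(s)\|(e^{\epsilon|s|}-1),
$$
which is less than $\frac12\im z$ for small $\epsilon$. So
$e^\omega R(z)e^{-\omega}$ is bounded uniformly in $j$. Since
$e^{\epsilon|x|}HP_{\{e\}}$ is Hilbert--Schmidt, so is
$e^{\epsilon|x|}R(z)HP_{\{e\}}$, and $G_z\in X_{-\epsilon}$.

The linear equations in (\ref{system}) hold because $R(z)$ inverts $H-z$. For the
quadratic one, take the $(x_g,y_g)$ entry of
$$
R(z)[H,f_i]R(z)=f_iR(z)-R(z)f_i ,
$$
and use $f_i(x_g)=1$ and $f_i(y_g)=0$. $\Box$

\medskip

The linear equations in (\ref{system}) imply, for $z\neq0$, that
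\begin{equation}\label{smooth}
a=-z^{-1}\one-z^{-2}h+z^{-2}h*a*h .
\end{equation}

\begin{lemma}\label{ae}
Let $\gamma>0$. For Lebesgue almost every $E\in\R$,
$$
\liminf_{\eta\downarrow0}\|G_{E+i\eta}\|_\gamma<\infty .
$$
\end{lemma}

\pf For a Borel set $B\subset\R$, let $t_B$ be the kernel of $1_B(H)H$, and let
$u(g)=\|t_B(g)\|_\HS$. Then $\mu(B)=\|u\|_{\ell^2}^2$ is a finite measure. The kernel
of $1_B(H)H^2$ is $k_B=t_B*t_B$, and $\|k_B(g)\|_\HS\leq(u*u)(g)$. If $\xi\geq0$ is
supported in $S_n$, (\ref{rd}) gives
$$
\sum_g\xi(g)(u*u)(g)=\lan u,\xi*\check u\ran\leq C(1+n)^r\mu(B)\|\xi\|_{\ell^2}.
$$
By duality the $\ell^2$ norm of $u*u$ on $S_n$ is at most $C(1+n)^r\mu(B)$.

Let $\mathcal H$ be the Hilbert space of kernels with squared norm
$\sum_ge^{-2\gamma|g|}\|a(g)\|_\HS^2$. It is continuously contained in $X_\gamma$.
We have shown that $\|k_B\|_{\mathcal H}\leq C\mu(B)$. So $k$ is an
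$\mathcal H$-valued measure of finite total variation, and
$$
F(z)=h*G_z*h=\int\frac{dk(\lambda)}{\lambda-z}.
$$
The function $F(\,\cdot+i\eta)$ is the convolution of $-(E+i\eta/2)^{-1}$ with the
Poisson integral of $k$ at height $\eta/2$. The latter is bounded in
$L^1(\R;\mathcal H)$, and the former is a Calder\'on--Zygmund kernel, uniformly in
$\eta$. The weak type $(1,1)$ inequality for Hilbert space valued functions
\cite[Chapter II, \S5]{St} gives
$$
|\{E:\|F(E+i\eta)\|_{\mathcal H}>t\}|\leq C/t
$$
with $C$ independent of $\eta$. By Fatou's lemma, the set where
$\|F(E+i/j)\|_{\mathcal H}\ra\infty$ as $j\ra\infty$ has measure at most $C/t$ for
every $t$. The lemma now follows from (\ref{smooth}). $\Box$

\head{Analytic continuation of the resolvent}

In this section $X=X_{\beta_0}$, and $\V$ is the set of all
$(z,a)\in(\C\setminus\{0\})\times X$ that satisfy (\ref{system}). By Lemma
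\ref{bilinear} it is relatively closed. By (\ref{smooth}), every point of $\V$
satisfies $a=\Phi(z,a)$, where
$$
\Phi(z,a)=-z^{-1}\one-z^{-2}h+z^{-2}\,h*\big(a(e)\one+Q(a,a)\big)*h .
$$
The map $\Phi$ is holomorphic with values in $X$. Its derivative in $a$ is
$$
\Phi'(z,a)b=z^{-2}\,h*\big(b(e)\one+Q(a,b)+Q(b,a)\big)*h .
$$

\begin{lemma}\label{reduce}
Let $(z_0,a_0)\in\V$, with $a_0\in X_\gamma$ for some $0\leq\gamma<\beta_0$. Then
$\Phi'(z_0,a_0)$ is compact on $X$. There are a neighbourhood $\Omega$ of $(z_0,0)$ in
some $\C\times\C^n$, an analytic subset $Z$ of $\Omega$, and a holomorphic map
$A:\Omega\ra X$ with $A(z_0,0)=a_0$, such that $(z,\xi)\mapsto(z,A(z,\xi))$ is a
homeomorphism from $Z$ onto a neighbourhood of $(z_0,a_0)$ in $\V$. Its inverse is the
restriction of a continuous affine map.
\end{lemma}

\pf By Lemma \ref{bilinear}, the expression in parentheses in $\Phi'(z_0,a_0)b$ is a
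bounded map from $X$ to $X_{(\beta_0+\gamma)/2}$. Compactness follows from Lemma
\ref{compact}.

Thus $1-\Phi'(z_0,a_0)$ is a Fredholm operator. Identify its null space with $\C^n$,
choose a closed complement $X'$, and let $\Pi$ be a bounded projection onto its range.
By the holomorphic implicit function theorem, the solutions of
$\Pi(a-\Phi(z,a))=0$ near $(z_0,a_0)$ are exactly
$$
a=A(z,\xi)=a_0+\xi+v(z,\xi),\qquad (z,\xi)\in\Omega,
$$
where $v:\Omega\ra X'$ is holomorphic. The points of $\V$ near $(z_0,a_0)$ are among
these. Let $Z$ be the set where $A(z,\xi)$ satisfies (\ref{system}). It is the common
zero set of a family of scalar holomorphic functions, and hence is analytic
\cite{Ch}. $\Box$

\medskip

The dimension of $Z$ is not known. The next lemma shows that it equals one at the
points that come from the resolvent, and this will be enough.

\begin{lemma}\label{isolated}
If $\im z>0$, then $G_z$ is an isolated point of $\{a:(z,a)\in\V\}$.
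\end{lemma}

\pf Suppose that $(z,a_j)\in\V$, $a_j\neq G_z$ and $a_j\ra G_z$. Put
$b_j=(a_j-G_z)/\|a_j-G_z\|_{\beta_0}$. Then $b_j=\Phi'(z,G_z)b_j+o(1)$. By Lemma
\ref{reduce} the operator $\Phi'(z,G_z)$ is compact, so a subsequence converges in $X$
to a unit vector $b$. It satisfies the linearization of (\ref{system}), so
$$
h*b=zb,\qquad b(g)=Q(G_z,b)(g)+Q(b,G_z)(g)\quad\mbox{for } g\neq e .
$$
Choose $0<\epsilon\leq\beta_0$ with $G_z\in X_{-\epsilon}$. By Lemma \ref{bilinear}, if
$b\in X_\beta$ with $|\beta|\leq\beta_0$, then $b\in X_{(\beta-\epsilon)/2}$. After
finitely many steps the exponent is negative, so $\sum_g\|b(g)\|^2<\infty$. For every
$v\in\h$, the function $\psi(x)=b(x^{-1})v$ then lies in $\ell^2$ and solves
$H\psi=z\psi$. As $z$ is not real, $b=0$, a contradiction. $\Box$

\begin{lemma}\label{puiseux}
Let $E\neq0$ be real. Suppose that $G_{z_j}$ is bounded in $X_\gamma$ for some
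$0\leq\gamma<\beta_0$ and some sequence $z_j\ra E$ with $\im z_j>0$. Then there are an
integer $m\geq1$ and a holomorphic function $a(t)$ on a disc about $0$, with values in
$X$, such that
$$
G_{E+t^m}=a(t)\qquad\mbox{for } 0<\arg t<\pi/m .
$$
\end{lemma}

\pf By (\ref{smooth}) and Lemma \ref{compact}, a subsequence of $G_{z_j}$ converges in
$X$. The limit $a_0$ lies in $X_\gamma$, and $(E,a_0)\in\V$. Apply Lemma \ref{reduce} at
this point. Call a point of $Z$ physical if it corresponds to some $(z,G_z)$ with
$\im z>0$. Through each physical point passes a piece of holomorphic curve made of
physical points. In particular, every neighbourhood of $(E,0)$ contains uncountably
many of them.

By Lemma \ref{isolated}, a physical point is isolated in the intersection of $Z$ with a
hyperplane $z={\rm const}$. So $Z$ has dimension exactly one there. We now use two
standard facts about analytic sets \cite[\S5, \S6]{Ch}. First, the closure $Z_1$ of the
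set of points where $Z$ has dimension one is an analytic curve. It contains $(E,0)$.
Second, a neighbourhood of $(E,0)$ in $Z_1$ is a finite union of branches. On each
branch either $z=E$ identically, or there is a holomorphic parametrization
$$
t\mapsto(E+t^m,\xi(t)),\qquad |t|<\epsilon .
$$

One branch contains uncountably many physical points, and it must be of the second
kind. Put $a(t)=A(E+t^m,\xi(t))$. The set $\{|t|<\epsilon,\ \im t^m>0\}$ consists of
$m$ sectors. In one of them $a(t)=G_{E+t^m}$ for uncountably many $t$. Both sides are
holomorphic, so they agree in that whole sector. Multiplying $t$ by an $m$th root of
unity moves the sector to $0<\arg t<\pi/m$. $\Box$

\medskip

We are ready for the main result.

\begin{theorem}\label{main}
Let $H$ be a periodic operator on a hyperbolic group, and let $0<\beta<\beta_0$. Every
real $E$ (every $E\neq0$, if $\dim\h=\infty$) has exactly one of the following
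properties. \par
{\rm(a)} There are an integer $m\geq1$ and a function $F(t)$, holomorphic in operator
norm on a disc about $0$, such that
$$
W_\beta R(E+t^m)W_\beta=F(t)\qquad\mbox{for } 0<\arg t<\pi/m .
$$

{\rm(b)} $\|W_\beta R(z)W_\beta\|\ra\infty$ as $z\ra E$ in the upper half plane. \par
\noindent Let $\N$ be the set of energies with property {\rm(b)}, together with $0$ if
$\dim\h=\infty$. Then $\N$ is closed, has Lebesgue measure zero, and does not depend on
$\beta$.
\end{theorem}

\pf If $\dim\h<\infty$ we can add a constant to $H$, so in all cases we may assume
$E\neq0$. The two properties exclude each other. Suppose that (b) fails for some weight
$W_\gamma$ with $0<\gamma<\beta_0$. We will show that (a) holds for every $\beta>0$.

We have
$$
\|W_\gamma HR(z)HP_{\{e\}}\|_\HS\leq\|W_\gamma HW_\gamma^{-1}\|\,
\|W_\gamma R(z)W_\gamma\|\,\|W_\gamma^{-1}HP_{\{e\}}\|_\HS ,
$$
and the outer two factors are finite by (\ref{decay}). So (\ref{smooth}) shows that
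$G_z$ is bounded in $X_\gamma$ along a sequence tending to $E$. Let $a(t)$ be given by
Lemma \ref{puiseux}, and choose a closed disc $|t|\leq\epsilon$ inside its domain. By
(\ref{weight}), the holomorphic functions $F_N(t)=\chi_NT_{a(t)}\chi_N$ satisfy
$\|F_N(t)\|\leq Ce^{4\beta_0N}$ on this disc.

On the slit $\{\arg t=\pi/2m,\ \epsilon'\leq|t|\leq\epsilon\}$ we have
$t^m=i|t|^m$, and therefore $\|F_N(t)\|\leq\epsilon'^{-m}$. In the slit disc, the
harmonic measure of the circle $|t|=\epsilon$, seen from any point with
$|t|<\epsilon'$, is at most $C(\epsilon'/\epsilon)^{1/2}$. Since $\log\|F_N\|$ is
subharmonic, we can choose $\epsilon'$ so that
$$
\|F_N(t)\|\leq C'e^{\beta N/2}\qquad\mbox{for } |t|<\epsilon' \mbox{ and all } N .
$$
Hence $\sum_{j,k}e^{-\beta(j+k)}P_{S_j}T_{a(t)}P_{S_k}$ converges uniformly in norm for
$|t|<\epsilon'$. This proves (a), and also that $\N$ is independent of $\beta$.

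If $E$ has property (a), the weighted resolvent is bounded in a half disc about $E$. So
no nearby energy has property (b), and $\N$ is closed. By Lemma \ref{ae} and
(\ref{weight}), property (b) fails almost everywhere. $\Box$

\medskip

Let $\T$ be the set of $E\notin\N$ at which (a) does not hold with $m=1$. The function
$(z-E)^{1/m}$ continues holomorphically across the real axis on each side of $E$. So
$\T$ has no accumulation point outside $\N$, and $\Reg=\R\setminus(\N\cup\T)$ is an
open set of full measure.

\begin{theorem}\label{kesten}
A periodic operator on a hyperbolic group has no singular spectrum outside $\N$. The
Kesten measure of any Cayley graph of such a group has a continuous density on
$\R\setminus\N$. The density is real analytic on $\Reg$, and its zeros in
$\sigma(L)\cap\Reg$ are isolated. On either side of a point $E\in\T$ it is a convergent
power series in $|\lambda-E|^{1/m}$.
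\end{theorem}

\pf Let $\psi$ have finite support. By Theorem \ref{main}, $\lan\psi,R(z)\psi\ran$ extends
continuously to $\R\setminus\N$. There the spectral measure of $\psi$ has the density
$\pi^{-1}\im\lan\psi,R(\lambda+i0)\psi\ran$, whose regularity is read off from (a). Such
$\psi$ are dense, which proves the first assertion. The support of the Kesten measure is
$\sigma(L)$. So if the density vanishes identically on a component of $\Reg$, that
component lies in the resolvent set. On any other component the zeros are isolated.
$\Box$

\medskip

If $\Gamma$ is nontrivial and torsion free, $\sigma(L)$ is an interval of positive length
\cite{MY,Pu}. The density is then positive and analytic on an open subset of full
measure in this interval.

\head{Manifolds of negative curvature}

Let $Y$ be a connected regular Riemannian covering of a closed manifold, and suppose that
the group $\Gamma$ of deck transformations is hyperbolic. The main example is the
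universal cover of a closed manifold of negative sectional curvature. Let
$H_Y=-\Delta+V$, where $V$ is real, bounded and $\Gamma$-invariant. Choose a bounded Borel
fundamental domain $Y_0$. This identifies $L^2(Y)$ with $\ell^2(\Gamma;\h)$, where
$\h=L^2(Y_0)$.

\begin{theorem}\label{manifold}
For small $\beta>0$, every real $E$ has exactly one of the properties {\rm(a)} and
{\rm(b)} of Theorem \ref{main}, with $R(z)=(H_Y-z)^{-1}$. The set $\N$ of energies with
property {\rm(b)} is closed and has measure zero, and $H_Y$ has no singular spectrum
outside $\N$.
\end{theorem}

\pf The integral kernel of $e^{-H_Y}$ is at most $e^{\|V\|_\infty}$ times the heat kernel
of $Y$ at time one. By \cite{CLY} it is therefore bounded by $Ce^{-d(y,y')^2/C}$. The
distance from $Y_0$ to $gY_0$ is at least $|g|/C-C$. So $H=-e^{-H_Y}$ satisfies
(\ref{decay}) and is a periodic operator.

The function $\Psi(u)=u^{-1}-(1-e^{-u})^{-1}$ is bounded and holomorphic for
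$|\im u|<\pi$, and
$$
(H_Y-z)^{-1}=e^{-z}(H+e^{-z})^{-1}+\Psi(H_Y-z).
$$
The last term is holomorphic in operator norm in a strip about the real axis. Near each
real $E$, the map $z\mapsto-e^{-z}$ is a holomorphic change of variable which preserves
the upper half plane and avoids $0$. It induces a holomorphic change of the variable
$(z-E)^{1/m}$. The assertions now follow from Theorems \ref{main} and \ref{kesten}.
$\Box$

\head{Limiting absorption and scattering}

In this section $H$ is either a periodic operator with $\dim\h<\infty$, or the operator
$H_Y$. In both cases $\chi_NR(z)$ is compact, and $\T$ and $\Reg$ are defined as above.
Let $\Lambda$ be multiplication by $1+|x|$.

Fix a compact interval $I\subset\Reg$, and a compact interval $J\subset\Reg$ containing $I$
in its interior. The matrix $R(z)$ continues from the upper half plane to a neighbourhood
of a rectangle
$$
\mathcal R=\{\re z\in J,\ |\im z|\leq d\}.
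$$
We call the continuation $R_+(z)$. It satisfies $\|\chi_NR_+(z)\chi_N\|\leq Ce^{cN}$ on
$\mathcal R$. The next lemma removes this exponential loss close to the real axis. When we
apply it several times, we do so on slightly larger intervals first. Bounded values of $N$
are absorbed into the constants.

\begin{lemma}\label{pl}
Let $N\geq4/d$, $\lambda\in I$, $k\in\{0,1\}$ and $y\in\{0,1/N\}$. Let $F$ be holomorphic
near $\mathcal R$ with values in a Banach space. Suppose that $\|F\|\leq Ae^{cN}$ on
$\mathcal R$, and that
$$
\|F(z)\|\leq A(1+N|z-\lambda|)^k
$$
on the segment $J+iy$. Then the last inequality holds, with $CA$ in place of $A$, whenever
$\re z\in I$ and $|\im z|\leq2/N$. The constant $C$ depends only on $I$, $J$, $d$ and $c$.
\end{lemma}

\pf The segment cuts $\mathcal R$ into two rectangles. Divide $F$ by $(N(z-\lambda)+4i)^k$
on the upper one and by $(N(z-\lambda)-4i)^k$ on the lower one. In each case the divisor is
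comparable to $(1+N|z-\lambda|)^k$. Seen from the points in question, the three sides other
than the segment have harmonic measure $O(1/N)$. The two constants theorem thus loses only a
factor $(e^{cN})^{O(1/N)}$. $\Box$

\begin{lemma}\label{lap}
For $\re z\in I$, $0\leq\im z\leq d$ and $M,N\geq1$,
\begin{equation}\label{ah}
\|\chi_NR_+(z)\chi_M\|\leq C(NM)^{1/2}.
\end{equation}
For every $s>1/2$, the operator $\Lambda^{-s}R_+(z)\Lambda^{-s}$ is compact and norm
continuous on this set.
\end{lemma}

\pf First let $M=N$. For $\im z\geq1/N$ we have $\|R(z)\|\leq N$, and Lemma \ref{pl} with
$k=0$ covers the remaining $z$. It follows that, for $\im z>0$,
$$
\|R(z)\chi_M\|^2=\|\chi_MR(z)\|^2=\frac{\|\chi_M\im R(z)\chi_M\|}{\im z}\leq\frac{CM}{\im z}.
$$
If $M\leq N$, this gives (\ref{ah}) for $\im z\geq1/N$, and Lemma \ref{pl} again covers the
rest. The case $N\leq M$ is symmetric.

Decompose both weights $\Lambda^{-s}$ over dyadic shells. By (\ref{ah}) the resulting double
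series converges uniformly, and its terms are continuous. The sum is compact for $\im z>0$,
and therefore also for $\im z=0$. $\Box$

\medskip

Let $\Lambda^s\phi\in\ell^2$ with $s>1/2$. By Lemma \ref{lap}, the spectral measure of $\phi$
has on $\Reg$ the continuous density
$$
\nu_\phi(\lambda)=\pi^{-1}\im\lan\phi,R_+(\lambda)\phi\ran .
$$
For each $\lambda$, the quantity $\nu_\phi(\lambda)^{1/2}$ is a seminorm in $\phi$. When it
vanishes, the outgoing solution has improved decay.

\begin{lemma}\label{agmon}
Let $\lambda\in I$, $s>1/2$ and $\nu_\phi(\lambda)=0$, and put $u=R_+(\lambda)\phi$. If
$s\leq1$, then $\|\Lambda^{-t}u\|\leq C\|\Lambda^s\phi\|$ for every $t>1-s$. If $s>1$, then
$\|u\|\leq C\|\Lambda^s\phi\|$ and $(H-\lambda)u=\phi$. The constants are uniform in $\lambda$.
\end{lemma}

\pf We may assume that $s\leq3/2$ and $\|\Lambda^s\phi\|=1$. Put $\sigma=s-1/2$. We claim that,
for every $0\leq\tau<\sigma$,
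\begin{equation}\label{vanish}
\nu_\phi(\lambda')\leq C|\lambda'-\lambda|^{2\tau}\qquad(\lambda'\in J).
\end{equation}
This holds for $\tau=0$. Suppose that it holds for some $\tau<\sigma$.

Put $\phi_j=\chi_{2^j}\phi$ and $\phi_{-1}=0$. By (\ref{ah}),
$\nu_{\phi-\phi_j}^{1/2}\leq C2^{-j\sigma}$. So $\nu_\phi=\sum_{j\geq0}d_j$, where
$d_j=\nu_{\phi_j}-\nu_{\phi_{j-1}}$, and the seminorm property gives
$$
|d_j(\lambda')|\leq C2^{-j\sigma}\big(|\lambda'-\lambda|^\tau+2^{-j\sigma}\big)
\leq C2^{-j(\sigma+\tau)}\big(1+2^j|\lambda'-\lambda|\big).
$$
Each $d_j$ is a combination of matrix elements of $R_+(z)$ and $R_+(\bar z)^*$. So it extends
holomorphically to $\mathcal R$, where it is at most $Ce^{c2^j}$. Lemma \ref{pl}, with $N=2^j$,
and Cauchy's estimate show that
$$
|d_j''(\lambda')|\leq C2^{j(2-\sigma-\tau)}\qquad\mbox{for } |\lambda'-\lambda|\leq2^{-j}.
$$
Since $\nu_\phi(\lambda)=0$, the sum $\nu_\phi(\lambda+\theta)+\nu_\phi(\lambda-\theta)$ is a second
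difference. For small $\theta>0$ it is therefore at most
$$
C\sum_{2^j\theta\leq1}\theta^22^{j(2-\sigma-\tau)}+C\sum_{2^j\theta>1}2^{-j\sigma}\theta^\tau
\leq C\theta^{\sigma+\tau}.
$$
As $\nu_\phi\geq0$, this is (\ref{vanish}) with $\tau$ replaced by $(\sigma+\tau)/2$. Iteration
proves the claim.

If $s>1$, take $\tau>1/2$. Then $|\lambda'-\lambda|^{-2}$ is integrable for the spectral measure of
$\phi$. So $R(\lambda+i\eta)\phi$ converges in norm, and the second assertion follows.

If $s\leq1$, then $\tau<1/2$. On the segment $\im z=1/N$, (\ref{vanish}) and the spectral theorem give
$$
\|R(z)\phi\|\leq CN^{1/2}|z-\lambda|^\tau\leq CN^{1/2-\tau}(1+N|z-\lambda|).
$$
By (\ref{ah}), $\|\chi_NR_+(z)(1-\chi_N)\phi\|\leq CN^{1/2-\sigma}$ for $\im z\geq0$. We can thus apply
Lemma \ref{pl} to $\chi_NR_+(z)\chi_N\phi$, and we obtain $\|\chi_Nu\|\leq CN^{1/2-\tau}$. Since $\tau$ can
be taken arbitrarily close to $s-1/2$, the first assertion follows. $\Box$

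\begin{theorem}\label{scat}
Let $q$ be multiplication by self-adjoint operators $q(x)$ on $\h$, with
$\|q(x)\|\leq C(1+|x|)^{-p}$ for some $p>1$. Then the eigenvalues of $H+q$ in $\Reg$ have finite
multiplicity and no accumulation point in $\Reg$, and $H+q$ has no singular continuous spectrum
outside $\N$. The wave operators
$$
\mathop{\mbox{\rm s-lim}}_{t\ra\pm\infty}e^{it(H+q)}e^{-itH}P_{\rm ac}(H)
$$
exist, and the range of each is the absolutely continuous subspace of $H+q$.
\end{theorem}

\pf Write $q=wvw$, where $w=\Lambda^{-p/2}$ and $v$ is bounded. Put $B(z)=wR_+(z)w$. For $\im z>0$
the resolvent identity reads
\begin{equation}\label{ls}
(1+B(z)v)\,w(H+q-z)^{-1}w=B(z).
\end{equation}

Suppose that $\lambda\in I$, $wu\in\ell^2$ and $u=-R_+(\lambda)qu$. Put $\phi=-qu$. Then
$\pi\nu_\phi(\lambda)=-\im\lan qu,u\ran=0$, and $\|\Lambda^{p-t}\phi\|\leq C\|\Lambda^{-t}u\|$ for every $t$.
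Start from $t=p/2$. Each use of Lemma \ref{agmon}, with $s=p-t$, lowers $t$ by any amount less than
$p-1$, until $s>1$. After finitely many steps we find
\begin{equation}\label{eig}
\|u\|\leq C\|wu\|,\qquad (H+q)u=\lambda u,
\end{equation}
with $C$ independent of $\lambda\in I$.

Conversely, let $u$ be an eigenfunction of $H+q$ with eigenvalue $\lambda\in I$. Since $\lambda$ is not an
eigenvalue of $H$, the vectors $-R(\lambda+i\eta)qu=R(\lambda+i\eta)(H-\lambda)u$ tend to $u$. So (\ref{eig})
holds for $u$. The operator $w(H+q+i)^{-1}$ is compact. An infinite orthonormal sequence of such
eigenfunctions would therefore satisfy $\|wu_j\|\ra0$, contrary to (\ref{eig}). This proves the
statement about eigenvalues.

Now let $\lambda\in\Reg$ not be an eigenvalue of $H+q$. If $\psi=-B(\lambda)v\psi$, then
$u=-R_+(\lambda)wv\psi$ satisfies $wu=\psi$ and $u=-R_+(\lambda)qu$. By (\ref{eig}), $\psi=0$. Since
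$B(\lambda)$ is compact, $1+B(\lambda)v$ is invertible. By (\ref{ls}) and Lemma \ref{lap},
$w(H+q-z)^{-1}w$ is bounded in a half disc about $\lambda$.

Let $\Reg'$ be the open set obtained by removing the eigenvalues from $\Reg$. We have shown that, on each
compact interval in $\Reg'$, the operator $w$ is smooth in the sense of Kato for both $H$ and $H+q$. As
$w$ has dense range, $H+q$ has no singular spectrum in $\Reg'$. By the Kato--Lavine theorem
\cite[Theorems XIII.30 and XIII.31]{RS}, the wave operators from $H$ to $H+q$ and from $H+q$ to $H$ exist on
the spectral subspaces of these intervals. The complement of $\Reg'$ is the union of $\N$ and a countable
set. So any singular continuous spectrum lies in $\N$. This complement has measure zero, so the spectral
subspaces just considered span the absolutely continuous subspaces of the two operators. The wave operators
therefore exist and are complete. $\Box$

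\end{document}
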